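\documentclass[11pt,a4paper]{article}
\usepackage[utf8]{inputenc}
\usepackage[T1]{fontenc}
\usepackage{a4wide,amsmath,amssymb,amsthm}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{context}[theorem]{Context}

\newcommand\ZZ{\mathbb{Z}}
\newcommand\QQ{\mathbb{Q}}
\newcommand\FF{\mathbb{F}}
\newcommand\DD{\mathbb{D}}
\newcommand\fm{\mathfrak{m}}
\newcommand\fn{\mathfrak{n}}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\Frac}{Frac}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\im}{im}
\DeclareMathOperator{\coker}{coker}

\begin{document}

\title{Absolute integral closures of arithmetic surfaces are coherent}
\author{Claude}
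\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Let $R$ be an excellent local domain of dimension two whose residue field is algebraic over a finite field. We prove that its absolute integral closure $R^+$ is coherent, in equal and in mixed characteristic. The same holds for $\ZZ[x]$ and $\FF_p[x,y]$. This completes the answer to the question of Aberbach and Hochster on the coherence of $R^+$ for complete local domains. We replace a condition on prime ideals by a finite list of matrix identities between integral elements. These identities are solved in characteristic $p$ with the Frobenius map, and then carried to characteristic zero by congruences. As applications, in dimension two over such residue fields, tight closure equals plus closure and Hilbert--Kunz multiplicities are rational, with no grading assumption.
\end{abstract}

\noindent{\bf Keywords.} Absolute integral closure, Coherent ring, Hensel Lemma, Tilting, Tight closure, Hilbert--Kunz multiplicity

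\tableofcontents

\section{Introduction}

All rings are commutative. We work in classical mathematics.

The absolute integral closure $R^+$ of a domain $R$ is its integral closure in an algebraic closure of $\Frac R$. Aberbach and Hochster \cite{AH} raised the question of when $R^+$ is \emph{coherent}, that is, when every matrix over $R^+$ has a finitely generated kernel. One motive is that coherence forces tight closure to agree with plus closure.

For a complete local domain the answer is yes in dimension at most one. It is no in dimension at least three: see \cite{AH} for characteristic $p$ and \cite{Asg,Pat} for characteristic zero. For rings containing $\QQ$ it is already no in dimension two \cite{Pat}. In dimension two and characteristic $p$, divisor classes of infinite order give an obstruction whenever the residue field is not algebraic over $\FF_p$. These arguments leave open the two-dimensional rings whose residue field is algebraic over a finite field, beginning with $\FF_p[[x,y]]$ and $\ZZ_p[[x]]$. We show that the answer is yes for all of them.

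\medskip
A small case shows what has to be done. Take $p\neq3$ and
\[
R=\ZZ_p[[x,y]]/(x^3+y^3+p^3).
\]
The linear relations between $x$, $y$ and $p$ form a module of rank two which is not free, and enlarging $R$ may create new relations. We need a finite extension beyond which no new relation appears. Section \ref{secExample} finds one with the group law of the cubic. In general nothing like that law is available.

\medskip
One step of our argument resembles the treatment of Zariski Main Theorem by Alonso, Coquand and Lombardi \cite{ACL}. They replace arguments made at prime ideals by finitely many polynomial identities between integral elements, and they combine such identities with the Newton process. We use their Multivariate Hensel Lemma, but not their particular computations with subresultants and strong transcendence. The property we need, that a module becomes trivial on the punctured spectrum, is a condition at all primes of height one. We replace it by matrix identities, called a \emph{certificate}, and we show that it is enough to satisfy suitable identities modulo $p$. A certificate can then be moved between two rings which share only a quotient, although the primes not containing $p$ are invisible in that quotient.

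\begin{theorem}[coherence, particular case]\label{main1}
Let $R$ be a complete local domain of dimension two whose residue field is algebraic over a finite field. Then the kernel of every matrix over $R^+$ is free of finite rank. In particular $R^+$ is coherent.
\end{theorem}

We shall prove a global statement. A \emph{finite extension} of $R$ means a subring of $R^+$ which contains $R$ and is a finite $R$-module. If $R$ is excellent, $R^+$ is the directed union of the normal finite extensions.

\begin{theorem}[coherence, general form]\label{main2}
Let $R$ be an excellent domain of dimension at most two. Assume that the residue field of every maximal ideal of height two is algebraic over a finite field. Let $\Phi$ be a matrix over $R^+$. Then there is a normal finite extension $S$ of $R$, containing the entries of $\Phi$, such that the kernel $K_S$ of $\Phi$ over $S$ is projective and the kernel of $\Phi$ over $R^+$ is $K_S\otimes_SR^+$.

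Hence $R^+$ is coherent, of weak global dimension at most two.
\end{theorem}

This applies to every two-dimensional domain finitely generated over $\ZZ$. Theorem \ref{main1} is a special case, because $R^+$ is local when $R$ is complete local. The hypothesis on the residue field cannot be dropped, and we obtain a full classification.

\medskip\noindent{\bf Theorem \ref{classification}.}
{\it Let $R$ be a complete local domain. Then $R^+$ is coherent if and only if either $\dim R\le1$, or $\dim R=2$ and the residue field is algebraic over a finite field.}

\medskip
There are two consequences in characteristic $p$.

\medskip\noindent{\bf Corollary \ref{corTight}.}
{\it If $R$ is as in Theorem \ref{main2} and has characteristic $p$, then $I^*=IR^+\cap R$ for every ideal $I$.}

\medskip\noindent{\bf Corollary \ref{corHK}.}
{\it In a two-dimensional Noetherian local ring of characteristic $p$ whose residue field is algebraic over $\FF_p$, all Hilbert--Kunz multiplicities are rational.}

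\medskip
The closest earlier results we know are the following. Tight closure equals plus closure for parameter ideals (Smith \cite{Sm}), and for homogeneous ideals of two-dimensional graded domains over finite fields (Brenner \cite{Br1}). The equality fails in dimension two over larger fields \cite{BM}. Hilbert--Kunz multiplicities are rational in graded dimension two (Brenner \cite{Br2}, Trivedi \cite{Tr}).

Our argument in characteristic $p$ follows the strategy of \cite{Br1}: find a repetition among the Frobenius pull-backs of a bundle, then apply the construction of Lange and Stuhler \cite{LS}. In place of semistable bundles on a curve we use the finite determinacy of Cohen--Macaulay modules, which goes back to Maranda, Dieterich and Yoshino (see \cite[Chapter 15]{LW}). In mixed characteristic we use the tilting equivalence and almost purity \cite{Sch,KL}. To make them applicable we adapt Belyi's two proofs of his theorem \cite{Be1,Be2} to the $p$-adic disc. Related \'etale presentations appear in \cite{Ach}.

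\medskip
The paper is arranged as follows.

Section \ref{secCrucial} introduces certificates and proves the crucial lemma, which produces them in characteristic $p$.

Section \ref{secProof} proves Theorem \ref{main2}.

Section \ref{secAppl} gives the two corollaries and solves the example.

Section \ref{secClass} proves the classification.

\section{The crucial lemma}\label{secCrucial}

\subsection{Basic tools: certificates}

We use the following standard facts about a normal Noetherian local domain $S$ of dimension two, with punctured spectrum $U_S$. A nonzero finite module is reflexive if and only if it has depth two. It is then locally free on $U_S$, and free over any regular local subring over which $S$ is finite. Restriction to $U_S$ is an equivalence between reflexive modules and vector bundles on $U_S$. We write $M^{**}$ for the bidual.

\begin{definition}
Let $(S,\fm)$ be a Noetherian local domain of dimension two and $M$ a finite $S$-module of rank $r$. A \emph{certificate} for $M$ over an $S$-algebra $D$ is a $D$-linear map $M\otimes_SD\to D^r$ whose cokernel is killed by a power of $\fm$.
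\end{definition}

Let $M=\coker\Theta$ and let $u,v$ be a system of parameters. A certificate is then a matrix $a$ over $D$ for which there are matrices $h,h'$ and an integer $n$ with
\begin{equation}\label{eqcert}
a\Theta=0,\qquad ah=u^n\mathrm I_r,\qquad ah'=v^n\mathrm I_r .
\end{equation}

\begin{lemma}\label{lemCert}~
\begin{enumerate}
\item A certificate over $D$ gives one over every $D$-algebra. A certificate over a filtered colimit comes from one of the terms.
\item Let $S'$ be a local finite extension of $S$ and $M'$ a finite $S'$-module of rank $r$. If there is a map $M\otimes_SS'\to M'$ with cokernel of finite length, a certificate for $M'$ over $D$ gives one for $M$ over $D$.
\item Let $D\supseteq S$ be a normal Noetherian local domain of dimension two, with $\fm D$ primary to the maximal ideal. Then $M$ has a certificate over $D$ if and only if $(M\otimes_SD)^{**}$ is free.
\end{enumerate}
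\end{lemma}

\begin{proof}
Item \emph{1} is clear from \eqref{eqcert}. For item \emph{2}, compose the two maps.

\emph{3.} A certificate extends to a map $(M\otimes D)^{**}\to D^r$. On $U_D$ this is a surjection of bundles of the same rank, so it is an isomorphism. Conversely, the map $M\otimes D\to(M\otimes D)^{**}$ is surjective on $U_D$, because the local rings of $U_D$ are fields or discrete valuation rings.
\end{proof}

\subsection{Approximate idempotents}

We consider square matrices $e$ with $e^2=\pi e$, where $\pi$ is a nonzero element of a domain. The first lemma corrects an approximate solution of this equation.

\begin{lemma}[Newton correction]\label{lemNewton}
Let $D$ be a Noetherian domain which is $\pi$-adically complete, and let $e_1$ be a square matrix with $e_1^2\equiv\pi e_1 \pmod{\pi^5}$. There is a matrix $e\equiv e_1\pmod{\pi^3}$ with $e^2=\pi e$.
\end{lemma}

\begin{proof}
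Write $e_1^2-\pi e_1=\pi^5\eta$. The matrix $\eta$ commutes with $e_1$. So $D[e_1,\eta]$ is a commutative finite $D$-algebra, and it is $\pi$-adically complete. By Hensel's lemma it contains an element $\zeta$ with
\[
\zeta+\pi^3\zeta^2=-\eta\,(1+4\pi^3\eta)^{-1}.
\]
Put $w=2e_1-\pi$, so that $w^2=\pi^2(1+4\pi^3\eta)$. For $e=e_1+\pi^3w\zeta$ we get
\[
e^2-\pi e=\pi^5\eta+\pi^3w^2(\zeta+\pi^3\zeta^2)=0.\qedhere
\]
\end{proof}

The next lemma turns a certificate into a factorization of $e$.

\begin{lemma}\label{lemExact}
Let $S$ be a Noetherian local domain of dimension two with parameters $u,v$. Let $e$ be a matrix of rank $s$ over $S$ with $e^2=\pi e$. Let $D$ be a normal local finite extension over which $\im e$ has a certificate. Then there are matrices $a,b,h$ over $D$ and an integer $n$ with
\[
e=ba,\qquad ab=\pi\mathrm I_s,\qquad ah=u^n\mathrm I_s .
\]
\end{lemma}

\begin{proof}
Generate $\im e$ by the columns of $e$, and take $a,h,h',n$ as in \eqref{eqcert}. Over $\Frac D$ the matrix $a$ has rank $s$ and vanishes on $\ker e$. Hence $e=ba$ for a matrix $b$ over $\Frac D$ which defines an injective map. Both $u^nb=eh$ and $v^nb=eh'$ have entries in $D$. Since $D$ is normal, so has $b$. Finally $e^2=\pi e$ reads $b(ab-\pi)a=0$, which gives $ab=\pi\mathrm I_s$.
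\end{proof}

Conversely, such a factorization modulo $\pi^3$ already gives an exact certificate.

\begin{lemma}[transfer]\label{lemTransfer}
Let $C$ be a local domain, not necessarily Noetherian, and $\pi\ne0$ an element of its maximal ideal. Let $x\in C$ and $e^2=\pi e$. Suppose that matrices $a,b,h$ over $C$ satisfy
\[
e\equiv ba,\qquad ab\equiv\pi\mathrm I_s,\qquad ah\equiv x^n\mathrm I_s\pmod{\pi^3}.
\]
Then $e$ has rank $s$. The matrix $a_1=\pi^{-1}ae$ has entries in $C$ and vanishes on $\ker e$, and its cokernel is killed by $\pi$ and by $x^n$.
\end{lemma}

\begin{proof}
We have $ae\equiv aba\equiv\pi a\pmod{\pi^3}$. So $a_1$ has entries in $C$ and $a_1\equiv a\pmod{\pi^2}$. Thus $a_1b=\pi(\mathrm I_s+\pi\theta)$ for some matrix $\theta$. The second factor is invertible, so $\pi$ kills $\coker a_1$. Since $a_1h\equiv x^n\mathrm I_s\pmod\pi$, so does $x^n$. In particular $e$ has rank at least $s$.

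Write $e-ba=\pi^3\eta$, and let $w\in\im e$ satisfy $aw=0$. Then $\pi w=ew=\pi^3\eta w$. As $1-\pi^2\eta$ is invertible, $w=0$. So $a$ is injective on $\im e$, and $e$ has rank at most $s$.
\end{proof}

\subsection{Crucial lemma}

\begin{context}\label{ctxp}
The ring $S$ is a complete normal local domain of dimension two and characteristic $p$. Its residue field $k$ is algebraic over $\FF_p$. We write $F$ for the Frobenius map.
\end{context}

The next lemma is a known consequence of finite determinacy. We give a short proof.

\begin{lemma}\label{lemFinite}
\emph{(Context \ref{ctxp})} If $k$ is finite, there are only finitely many reflexive $S$-modules of a given rank $r$, up to isomorphism.
\end{lemma}

\begin{proof}
The ring $S$ is finite over some $A=k[[u,v]]$. Put $N=r\cdot\operatorname{rank}_AS$. The reflexive modules of rank $r$ are the modules $M_\rho=A^N$ defined by $A$-algebra maps $\rho:S\to\mathbb M_N(A)$. These maps form a closed subset of the compact module $\Hom_A(S,\mathbb M_N(A))$. So it suffices to show that each isomorphism class is open.

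Fix $M=M_\rho$ and an exact sequence $0\to K\to P\to M\to0$ with $P$ finite free. The module $\Ext^1_S(M,K)$ has finite length, so it is killed by $\alpha=u^n$ and $\beta=v^n$ for some $n\geq1$. Multiplication by $\alpha$ or $\beta$ on $M$ then factors through $P$. Hence $\alpha$ and $\beta$ kill $\Ext^1_S(M,-)$.

Let $\gamma\in\{\alpha,\beta\}$ be a nonzerodivisor on a module $Q$. For any map $f:M\to Q/\gamma^2Q$, the reduction of $f$ modulo $\gamma$ lifts to $Q$. Indeed, the obstruction in $\Ext^1_S(M,Q)$ is $\gamma$ times the obstruction to lifting $f$.

Now let $\rho'\equiv\rho$ modulo $(\alpha^2,\beta^2)$ and put $M'=M_{\rho'}$. The identity of $A^N$ gives an $S$-linear surjection $f:M\to M'/(\alpha^2,\beta^2)M'$. Apply the previous paragraph to $(Q,\gamma)=(M'/\alpha^2M',\beta)$, and then to $(M',\alpha)$. We get a map $M\to M'$ congruent to $f$ modulo $(\alpha,\beta)$. It is surjective by Nakayama's lemma. It is therefore bijective, both modules being free of rank $N$ over $A$.
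\end{proof}

\begin{lemma}[periodicity]\label{lemPeriod}
\emph{(Context \ref{ctxp})} Let $M$ be reflexive and put $M_n=(F^{n*}M)^{**}$. There are $i<j$ with $M_i\simeq M_j$.
\end{lemma}

\begin{proof}
All the $M_n$ have the same rank, so Lemma \ref{lemFinite} settles the case of a finite field.

In general $k$ is perfect and $S$ is an isolated singularity. By Artin's algebraization theorem \cite[Theorem 3.8]{Art}, $S$ is the completed local ring of a $k$-scheme $Y$ of finite type at a rational point $y$. By \cite[Th\'eor\`eme 3]{El}, a finite $S$-module which is locally free on $U_S$ comes from the henselization of $\mathcal O_{Y,y}$. After replacing $Y$ by an \'etale neighbourhood, $M$ thus comes from a coherent sheaf on $Y$.

The scheme, the point and the sheaf are defined over a finite subfield of $k$. Let $(S^0,\fm^0)$ be the completed local ring of such a model, and $M^0$ the corresponding module. The map $S^0\to S$ is flat and local, $\fm^0S$ is the maximal ideal of $S$, and $M=M^0\otimes_{S^0} S$. By faithful flatness, $S^0$ is a normal domain of dimension two and $M^0$ is reflexive. Frobenius pull-backs and biduals commute with this base change. So the result for $M^0$ gives the result for $M$.
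\end{proof}

\begin{proposition}[crucial lemma]\label{crucial}
\emph{(Context \ref{ctxp})} For every finite $S$-module $M$ there are a normal finite extension $S'$, \'etale over $U_S$, and an integer $i$, such that $M$ has a certificate over $(S')^{1/p^i}$.
\end{proposition}

\begin{proof}
By Lemma \ref{lemCert} we may assume that $M$ is reflexive, say of rank $r$. Take $i<j$ as in Lemma \ref{lemPeriod} and put $q=p^{j-i}$. We obtain an additive map $\varphi:M_i\to M_i$, with $\varphi(sw)=s^q\varphi(w)$, whose linearization is an isomorphism on $U_S$.

Let $K=\Frac S$. By Lang's theorem, $M_i\otimes K^{\rm sep}$ has a basis $w_1,\dots,w_r$ fixed by $\varphi$. Let $K'$ be the field generated by the coordinates of these vectors in a $K$-basis, and let $S'$ be the integral closure of $S$ in $K'$.

Take a nonempty affine open set $\Spec D\subseteq U_S$ on which $M_i$ is free. In coordinates we have $\varphi(w)=Gw^{(q)}$ with $G\in\mathrm{GL}_r(D)$, where the exponent $(q)$ is applied to each entry. The matrix $X$ with columns $w_1,\dots,w_r$ satisfies
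\[
X^{(q)}=G^{-1}X .
\]
These $r^2$ equations in $r^2$ unknowns define a finite free $D$-algebra. It is \'etale, because the Jacobian matrix is invertible. So it is a product of normal domains, and the subring $D[X]$ of $K'$ is one of the factors. Hence $D[X]=S'\otimes_SD$, and $S'$ is \'etale over $U_S$.

Moreover $(\det X)^{q-1}=(\det G)^{-1}$ is a unit. So $w_1,\dots,w_r$ is a basis of $M_i\otimes S'$ on all of $U_{S'}$, and $(M_i\otimes S')^{**}$ is free. Extracting $p^i$-th roots identifies the composite of $F^i:S\to S$ and $S\subseteq S'$ with the inclusion $S\subseteq(S')^{1/p^i}$. Therefore $(M\otimes_S(S')^{1/p^i})^{**}$ is free, and Lemma \ref{lemCert} applies.
\end{proof}

\section{Proof of the coherence theorem}\label{secProof}

We first prove the following local form.

\begin{theorem}\label{mainLocal}
Let $S$ be a complete local domain of dimension two whose residue field $k$ is algebraic over $\FF_p$. Every finite $S$-module has a certificate over $S^+$.
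\end{theorem}

By Lemma \ref{lemCert} we are free to replace $S$ by a finite extension. In characteristic $p$, the theorem follows from Proposition \ref{crucial} applied to the normalization. So assume that $S$ is normal of characteristic zero, and let $W$ be the ring of Witt vectors of $k$.

\subsection{Removing the branch points}

\begin{proposition}\label{propBelyi}
There are a normal finite extension $S_0$ of $S$ and an element $x\in S_0$ such that $S_0$ is finite over the power series ring $A=W[[x]]$, and $S_0[1/p]$ is \'etale over $A[1/p]$.
\end{proposition}

\begin{proof}
By Cohen's theorem, $S$ is finite over some $A=W[[x]]$. Let $\DD$ be the set of elements of absolute value less than $1$ in an algebraic closure of $W[1/p]$. The maximal ideals of $A[1/p]$ are the kernels of the evaluations at points of $\DD$. The points above which $S$ is not \'etale form a finite set. We keep track of a finite set $B\subseteq\DD$ containing these branch points.

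Let $f\in W[x]$ be a distinguished polynomial, that is, monic of degree $n\ge1$ and congruent to $x^n$ modulo $p$. Then $A$ is finite over $W[[y]]$ for $y=f(x)$, and $A=W[[y]][X]/(f(X)-y)$. So we may replace $x$ by $f(x)$, provided that we replace $B$ by
\begin{equation}\label{eqB}
f(B)\cup\{f(z) : z\in\DD,\ f'(z)=0\}.
\end{equation}
If $S$ has no branch points we are done, so assume that it has some.

\smallskip\noindent\emph{Step 1: we make $B$ algebraic over $\QQ_p$.}
Let $g\in W[x]$ be the squarefree distinguished polynomial whose roots are the branch points. In the $p$-adically complete ring $E=A/gA$, the element $g'(x)$ divides some power $p^c$. Choose a distinguished polynomial $g_1\equiv g\pmod{p^{2c+1}}$ whose coefficients are Witt vectors over a finite subfield of $k$.

In $E$, the element $g_1'(x)$ is a unit multiple of $g'(x)$, and $g_1(x)\in p\,g_1'(x)^2E$. The Newton process gives a root of $g_1$ in $x+pE$. Lift it to $x_1\in x+pA$. Then $A=W[[x_1]]$ and $g_1(x_1)\in gA$. In the coordinate $x_1$ we may take for $B$ the set of roots of $g_1$.

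\smallskip\noindent\emph{Step 2: we make $B$ a subset of $p\ZZ_p$.}
Let $n$ be the largest degree over $\QQ_p$ of a point of $B$, and suppose $n>1$. The minimal polynomial $f$ of a point of degree $n$ is distinguished. It sends that point to $0$ and increases no degree, and the roots of $f'$ have degree less than $n$. So the set \eqref{eqB} has no point of degree greater than $n$, and fewer points of degree $n$ than $B$. We repeat until $n=1$.

\smallskip\noindent\emph{Step 3: we make $B=\{0\}$.}
Let $B=\{b_1,\dots,b_l\}\subseteq p\ZZ_p$ and $g=\prod_i(x-b_i)$. Write $1/g=\sum_ic_i/(x-b_i)$ with $c_i\in\QQ_p$. Choose $\nu\ge0$ such that all $p^\nu c_i$ lie in $\ZZ_p$, and choose \emph{positive} integers $n_i\equiv p^\nu c_i\pmod{p^{\nu+1}}$. The polynomial $f=\prod_i(x-b_i)^{n_i}$ is distinguished, and
\[
\frac{f'}f=\sum_i\frac{n_i}{x-b_i}=\frac{p^\nu(1+p\,h(x))}{g(x)}\qquad\text{with }h\in\ZZ_p[x].
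\]
So $f'$ has no zero in $\DD\setminus B$, and the set \eqref{eqB} is $\{0\}$.

\smallskip\noindent\emph{Step 4.}
The residue field of $A[1/p]$ at $(x)$ has characteristic zero. Let $m$ be a common multiple of the ramification indices of $S$ above $(x)$, and let $S_0$ be the normalization of $S[x^{1/m}]$. By Abhyankar's lemma, $S_0[1/p]$ is \'etale over $W[[x^{1/m}]][1/p]$. We rename $x^{1/m}$ as $x$.
\end{proof}

\subsection{The case of mixed characteristic}

\begin{context}\label{ctxmixed}
We take $S=S_0$ and $A=W[[x]]$ as in Proposition \ref{propBelyi}. Choose compatible $p$-power roots of $p$ and $x$ in $S^+$. Put
\[
A_n=W[p^{1/p^n}][[x^{1/p^n}]],\qquad A_\infty=\bigcup_nA_n,\qquad
A^\flat=k[[t,x]],\qquad A^\flat_\infty=\bigcup_nk[[t^{1/p^n},x^{1/p^n}]].
\]
Each $A_n$ is regular. We identify $A_\infty/pA_\infty$ with $A^\flat_\infty/tA^\flat_\infty$ by sending $p^{1/p^n}$ to $t^{1/p^n}$ and fixing the roots of $x$. The letter $\pi$ stands for $p^{1/p^3}$ on one side and for $t^{1/p^3}$ on the other. Thus $\pi^5$ divides $p$, respectively $t$.
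\end{context}

A \emph{cover} of $A_\infty$ is the integral closure of $A_\infty$ in a connected finite \'etale $A_\infty[1/p]$-algebra. Covers of $A^\flat_\infty$ are defined in the same way, with $t$ in place of $p$. A cover is a normal local domain. It is a directed union of normal finite extensions of $A$, respectively $A^\flat$. Covers of $A^\flat_\infty$ are perfect rings.

We quote two results.

\begin{itemize}
\item[(E)] Let $B$ be a ring which is henselian along a nonzerodivisor $\varpi$, with $\varpi$-adic completion $\widehat B$. Base change is an equivalence between the finite \'etale algebras over $B[1/\varpi]$ and those over $\widehat B[1/\varpi]$ \cite[Proposition 5.4.53]{GR}.
\item[(T)] Let $P$ be a perfectoid algebra over a perfectoid field of characteristic zero, with tilt $P^\flat$, and let $t^\sharp=p$. Every finite \'etale $P$-algebra $Q$ is perfectoid, and its ring $Q^\circ$ of power-bounded elements is almost finite \'etale over $P^\circ$. The functor $Q\mapsto Q^\flat$ is an equivalence onto the finite \'etale $P^\flat$-algebras, and $Q^\circ/p\simeq Q^{\flat\circ}/t$ naturally in $Q$. See \cite[Theorems 5.2, 5.25, 7.9 and Lemma 6.2]{Sch}, and also \cite{KL}.
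\end{itemize}

We need them for rings which are not complete.

\begin{lemma}\label{lemTilt}
\emph{(Context \ref{ctxmixed})}
\begin{enumerate}
\item There is an equivalence $C\mapsto C^\flat$ between covers of $A_\infty$ and covers of $A^\flat_\infty$, with natural isomorphisms $C/pC\simeq C^\flat/tC^\flat$ extending the one above.
\item For each cover $C$ of $A_\infty$ there are finitely many $\alpha_i,\beta_i\in C$ such that
\[
\sum\nolimits_i\Tr(z\alpha_i)\,\beta_i\equiv\pi z\pmod{pC}\qquad\text{for all }z\in C,
\]
where $\Tr$ is the trace to $A_\infty$.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $(B,\varpi)$ be $(A_\infty,p)$ or $(A^\flat_\infty,t)$. This pair is henselian. Let $C$ be a cover of $B$. The trace form of $C[1/\varpi]$ is nondegenerate, and $\Tr(C)\subseteq B$ by normality. So multiplication on $C$ by some power of $\varpi$ factors through a finite free $B$-module. It follows that
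\[
\widehat C[1/\varpi]=C\otimes_B\widehat B[1/\varpi],
\]
with its natural topology.

We claim that $\widehat C$ is the ring of power-bounded elements of this algebra. Up to an element of $\widehat C$, a power-bounded element is some $z\in C[1/\varpi]$. Then $\varpi^lz^n\in\widehat C\cap C[1/\varpi]=C$ for a fixed $l$ and all $n$. Choose a normal finite extension $C_0\subseteq C$ of $A$ or $A^\flat$ with $z\in\Frac C_0$. All the $\varpi^lz^n$ lie in $C_0$. Since $C_0$ is Noetherian and normal, $z\in C_0$. This proves the claim.

The claim for $C=B$ and the identification in Context \ref{ctxmixed} show that $\widehat A_\infty[1/p]$ is perfectoid over the completion of $W[p^{1/p^\infty}][1/p]$, with tilt $\widehat A^\flat_\infty[1/t]$. Item \emph{1} now follows from (E) and (T), since $C/\varpi C=\widehat C/\varpi\widehat C$.

By (T), $\pi$ times the diagonal idempotent of $\widehat C[1/p]$ has the form $\sum_i\alpha_i\otimes\beta_i$ with $\alpha_i,\beta_i\in\widehat C$. This means that $\sum_i\Tr(z\alpha_i)\beta_i=\pi z$ for all $z$. Replacing $\alpha_i,\beta_i$ by elements of $C$ congruent to them modulo $p$ gives item \emph{2}.
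\end{proof}

Let $S_n$ be the normalization of the compositum of $S$ and $A_n$. It is finite free over $A_n$, and \'etale over $A_n$ after inverting $p$. The union $C=\bigcup_nS_n$ is a cover of $A_\infty$.

\begin{lemma}\label{lemIdem}
\emph{(Context \ref{ctxmixed})} Let $M$ be a finite $S$-module. For $n$ large there is a square matrix $e$ over $S_n$ with $e^2=\pi e$ and $\im e\simeq(M\otimes_SS_n)^{**}$.
\end{lemma}

\begin{proof}
Take $\alpha_i,\beta_i$ as in Lemma \ref{lemTilt}. Choose $n\ge3$ so large that $S_n$ contains them and the degree of $S_n$ over $A_n$ has reached its limiting value. Then $\Tr$ restricts to the trace of $S_n$ over $A_n$.

The $A_n$-linear map $\theta(z)=\sum_i\Tr(z\alpha_i)\beta_i$ preserves $S_n$. It is congruent to $\pi$ modulo $pC\cap S_n=pS_n$. So $\theta=\pi\theta_1$, where $\theta_1$ is congruent to the identity modulo $p/\pi$, hence is an automorphism of the $A_n$-module $S_n$. After replacing $\beta_i$ by $\theta_1^{-1}(\beta_i)$ we have $\theta=\pi$ exactly.

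Thus $\varepsilon=\sum_i\alpha_i\otimes\beta_i$ is $\pi$ times the diagonal idempotent of $S_n[1/p]$. The ring $S_n\otimes_{A_n}S_n$ has no $p$-torsion, so
\[
(z\otimes1)\varepsilon=(1\otimes z)\varepsilon\quad(z\in S_n),\qquad\sum\nolimits_i\alpha_i\beta_i=\pi .
\]
The module $M'=(M\otimes_SS_n)^{**}$ is free over $A_n$. So $P=S_n\otimes_{A_n}M'$ is free over $S_n$, acting on the first factor. Let $\mu:P\to M'$ be the multiplication, which is surjective, and define $\sigma:M'\to P$ by $\sigma(w)=\sum_i\alpha_i\otimes\beta_iw$. The two identities say that $\sigma$ is $S_n$-linear and that $\mu\sigma=\pi$. In particular $\sigma$ is injective, and we take $e=\sigma\mu$.
\end{proof}

\begin{proof}[End of the proof of Theorem \ref{mainLocal}]
Let $M$ have rank $r$, and take $n$ and $e$ as in Lemma \ref{lemIdem}.

\smallskip\noindent\emph{Passing to characteristic $p$.}
Choose a matrix $e_1$ over $C^\flat$ with the same image as $e$ in $C^\flat/tC^\flat=C/pC$. Let $D\subseteq C^\flat$ be a normal finite extension of $A^\flat$ containing $\pi$ and the entries of $e_1$. The entries of $e_1^2-\pi e_1$ lie in $tC^\flat\cap D=tD$. By Lemma \ref{lemNewton} there is a matrix $e^\flat$ over $D$ with
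\[
(e^\flat)^2=\pi e^\flat,\qquad e^\flat\equiv e_1\pmod{\pi^3}.
\]
Let $s$ be its rank.

\smallskip\noindent\emph{Solving there.}
The ring $D$ satisfies Context \ref{ctxp}. By Proposition \ref{crucial}, $\im e^\flat$ has a certificate over $(D')^{1/p^i}$ for some $i$ and some normal finite extension $D'$ which is \'etale over $U_D$. By Lemma \ref{lemExact} there are matrices over $(D')^{1/p^i}$ and an integer $m$ with
\[
e^\flat=b^\flat a^\flat,\qquad a^\flat b^\flat=\pi\mathrm I_s,\qquad a^\flat h^\flat=x^m\mathrm I_s .
\]
The compositum of $C^\flat[1/t]$ and $D'$ is finite \'etale over $C^\flat[1/t]$. The integral closure of $C^\flat$ in it is therefore a cover. Being perfect, this cover contains $(D')^{1/p^i}$. By Lemma \ref{lemTilt} it is $(C')^\flat$ for a cover $C'$ of $A_\infty$ containing $C$.

\smallskip\noindent\emph{Coming back.}
Reduce $a^\flat,b^\flat,h^\flat$ modulo $t$, and lift the results to matrices $a,b,h$ over $C'$. Then
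\[
e\equiv ba,\qquad ab\equiv\pi\mathrm I_s,\qquad ah\equiv x^m\mathrm I_s\pmod{\pi^3}.
\]
By Lemma \ref{lemTransfer}, $s=r$ and $\pi^{-1}ae$ is a certificate over $C'$ for the $S_n$-module $\im e$. By Lemma \ref{lemCert}, $M$ has a certificate over $C'$. Finally $C'$ is a domain integral over $S$, so it embeds in $S^+$ over $S$.
\end{proof}

\subsection{From complete rings to excellent rings}

\begin{lemma}\label{lemDescent}
Let $O$ be an excellent normal local domain of dimension two whose residue field is algebraic over $\FF_p$. Let $\fn$ be a maximal ideal of $O^+$. Every finite $O$-module $M$ has a certificate over $H=(O^+)_\fn$.
\end{lemma}

\begin{proof}
The completion $\widehat O$ is a normal domain. By Theorem \ref{mainLocal}, $M$ has a certificate over a finite extension $D$ of $\widehat O$. By Popescu's theorem \cite{Po}, $\widehat O$ is a filtered colimit of smooth $O$-algebras. For one of them, say $P$, the algebra $D$ descends to a finite $P$-algebra $D_P$ with $\Spec D_P\to\Spec P$ surjective \cite[8.8.2 and 8.10.5]{EGA}. After enlarging $P$, the identities \eqref{eqcert} are solved in $D_P$.

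The map $P\to\widehat O$ gives a point of $P$ with values in the residue field of $H$. Every monic polynomial over $H$ splits, so $H$ is henselian. By the Multivariate Hensel Lemma \cite[Corollary 4.5]{ACL}, a square polynomial system over $H$ with a simple residual zero has a zero lifting it. Apply this to a standard smooth presentation of $P$ near our point, after fixing lifts of the free variables. We obtain an $O$-algebra map $P\to H$.

The finite $H$-algebra $D_P\otimes_PH$ has a prime ideal above $(0)$. The quotient by this prime is $H$ itself, since $H$ is normal with algebraically closed fraction field. So there is an $O$-algebra map $D_P\to H$, and it carries the certificate to $H$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main2}]
Let $S$ run through the normal finite extensions of $R$ containing the entries of $\Phi$. The kernel $K_S$ is reflexive. For $S\subseteq S'$ we have
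\begin{equation}\label{eqker}
K_{S'}=(K_S\otimes_SS')^{**}.
\end{equation}
Indeed, both sides are reflexive, and $S'$ is flat over $S$ at its primes of height at most one.

Let $Z(S)$ be the set of primes at which $K_S$ is not free. It is closed and consists of primes of height two, so it is finite. By \eqref{eqker}, contraction maps $Z(S')$ into $Z(S)$.

Suppose that no $Z(S)$ is empty. Then their inverse limit is nonempty. So there is a maximal ideal $\fn$ of $R^+$ with $\fn\cap S\in Z(S)$ for all $S$. Fix one $S$ and apply Lemma \ref{lemDescent} to $O=S_{\fn\cap S}$. The module $K_S\otimes_S O$ has a certificate over $(R^+)_\fn$, hence over $S'_{\fn\cap S'}$ for some $S'\supseteq S$. By Lemma \ref{lemCert} and \eqref{eqker}, $K_{S'}$ is free at $\fn\cap S'$. This is a contradiction.

So some $K_S$ is projective. Then \eqref{eqker} reads $K_{S'}=K_S\otimes_SS'$ for all $S'\supseteq S$. Passing to the union, the kernel of $\Phi$ over $R^+$ is $K_S\otimes_SR^+$, which is finitely generated and projective. Thus $R^+$ is coherent, and every finitely presented $R^+$-module has projective dimension at most two.
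\end{proof}

\noindent\emph{Remark.} The proof uses compactness twice. As it stands, it gives no bound for the degree of $S$.

\section{Closure operations and multiplicities}\label{secAppl}

\subsection{Tight closure}

Let $R$ be a domain of characteristic $p$. An element $z$ lies in the tight closure $I^*$ if there is $c\ne0$ with $cz^q\in I^{[q]}$ for all large powers $q$ of $p$. The following deduction from coherence is the known one.

\begin{corollary}\label{corTight}
If $R$ is as in Theorem \ref{main2} and has characteristic $p$, then $I^*=IR^+\cap R$ for every ideal $I$.
\end{corollary}

\begin{proof}
The inclusion $IR^+\cap R\subseteq I^*$ is standard. Let $z\in I^*$. The ideal $J=(IR^+:z)$ contains $c^{1/q}$ for all large $q$, and it is finitely generated by coherence.

Suppose that $J\ne R^+$. Its generators lie in a prime ideal of some finite extension $S$. Choose a discrete valuation which is nonnegative on $S$ and positive on that prime, and extend it to a $\QQ$-valued valuation $v$ of $\Frac R^+$. Then $v$ has a positive lower bound on $J$, whereas $v(c^{1/q})$ tends to $0$. So $J=R^+$ and $z\in IR^+$.
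\end{proof}

\noindent\emph{Remark.} Let $(R,\fm)$ be local of mixed characteristic and as in Theorem \ref{main2}. An element $z$ lies in Heitmann's full extended plus closure of $I$ \cite{He} if there is $c\ne0$ with $c^{1/n}z\in(I,p^N)R^+$ for all $n$ and $N$. The same proof shows that this closure equals $IR^+\cap R$ when $I$ is $\fm$-primary.

\subsection{Hilbert--Kunz multiplicities}

\begin{corollary}\label{corHK}
Let $(R,\fm)$ be a two-dimensional Noetherian local ring of characteristic $p$ whose residue field is algebraic over $\FF_p$. For every $\fm$-primary ideal $I$, the number
\[
e_{HK}(I)=\lim_{q\to\infty}\ell(R/I^{[q]})/q^2
\]
is rational.
\end{corollary}

\begin{proof}
By invariance under completion and the associativity formula, we may assume that $R$ is a complete domain. Passing to a finite extension multiplies $e_{HK}$ by a positive rational number. These three facts are recalled in \cite{Hu}.

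Apply Theorem \ref{main2} to a row of generators of $I$. We get a finite extension $S$ over which $S/IS$ has a finite free resolution $G$. By \cite{PS}, $F^{n*}G$ is a resolution of $S/I^{[q]}S$ for $q=p^n$. Seibert \cite{Se} proved that, over a complete local ring with perfect residue field, the Euler characteristic of the $n$-th Frobenius pull-back of a finite free complex with homology of finite length is a polynomial in $p^n$ with rational coefficients. The number $e_{HK}(IS)$ is the coefficient of degree two in this polynomial.
\end{proof}

\subsection{An example}\label{secExample}

We return to $R=\ZZ_p[[x,y]]/(x^3+y^3+p^3)$ with $p\ne3$. Let $B=\ZZ[1/3][x,y,z]/(x^3+y^3+z^3)$, and let $B'$ be a copy of $B$ with variables $X,Y,Z$. The classical tangent construction on the cubic is the map $B\to B'$ given by
\[
x=X(Y^3-Z^3),\qquad y=Y(Z^3-X^3),\qquad z=Z(X^3-Y^3).
\]
It is well defined because
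\[
a(b-c)^3+b(c-a)^3+c(a-b)^3=(a-b)(b-c)(c-a)(a+b+c).
\]
Since $3$ is invertible, the three quartics vanish together on $\Spec B'$ only where $X=Y=Z=0$. So the map is finite. It is injective, because $B$ and $B'$ are domains of the same dimension. Hence the map $B\to R^+$ with $z\mapsto p$ extends to $B'$.

In $R^+$, the triple $(x,y,p)$ is now the cross product of
\[
(X^2,Y^2,Z^2)\qquad\text{and}\qquad(YZ,XZ,XY).
\]
Over any normal finite extension containing $X,Y,Z$, these two vectors form a basis of the relations between $x,y,p$ on the punctured spectrum, hence everywhere. So they form a basis of the relations over $R^+$.

\section{Complete local domains with coherent $R^+$}\label{secClass}

The next proposition is the divisor class obstruction mentioned in the introduction. We write out a proof which also covers mixed characteristic. The bound on the flat dimension follows the idea of \cite{AH}.

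\begin{proposition}\label{propConverse}
Let $R$ be a complete local domain of dimension two. Assume that its residue field $k$ has characteristic $p$ and is not algebraic over $\FF_p$. Then $R^+$ is not coherent.
\end{proposition}

\begin{proof}
We have $R^+=A^+$ for a complete regular local ring $A$ with residue field $k$ and regular parameters $u,v$, where $u=p$ in mixed characteristic. Suppose that $R^+$ is coherent.

By normality, the radical of $uR^+$ is $\bigcup_nu^{1/p^n}R^+$. The quotient by this ideal is a perfect ring of characteristic $p$. So the maximal ideal of $R^+$ is the union of the ideals $(u^{1/p^n},v^{1/p^n})$. Each of them is generated by a regular sequence. Hence the residue field of $R^+$ has flat dimension at most two. By coherence, finitely presented modules have minimal resolutions by finite free modules, and these must have length at most two. So the kernel of every matrix over $R^+$ is free.

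Let $\Gamma$ be the smooth plane cubic $f(u,v,y)=0$ over $\FF_p$, where $f=y^3+u^3+v^3$ if $p\ne3$, and $f=y^3-yu^2-uv^2$ if $p=3$. Its torsion points are algebraic over $\FF_p$. So, over a finite extension of $k$, it carries a line bundle $L$ of degree zero and infinite order. Replacing $A$ by a regular finite extension with the same parameters, we may assume that $L$ is defined over $k$.

The ring $S=A[y]/(f)$ is a normal local domain, because its tangent cone is the cone over $\Gamma_k$. The blow-up $X$ of its closed point is regular, with exceptional curve $\Gamma_k$. Since $H^2$ vanishes on a curve and $S$ is complete, $L$ lifts to a line bundle $\mathcal L$ on $X$. If $\mathcal L^n$ is trivial on $U_S$, then $\mathcal L^n\simeq\mathcal O_X(j\Gamma_k)$ for some $j$. Taking degrees on $\Gamma_k$ gives $j=0$, hence $n=0$. So the reflexive module $M=H^0(U_S,\mathcal L)$ has infinite order in the class group of $S$.

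Write $M$ as the kernel of a matrix $\Phi$ over $S$. The kernel of $\Phi$ over $R^+$ is free of rank one. Let $S'$ be a normal finite extension of $S$ containing the coordinates of a generator. That vector also generates the kernel over $S'$. By \eqref{eqker}, the class of $M$ becomes trivial over $S'$. Taking norms, it is killed by the degree of $S'$ over $S$. This is a contradiction.
\end{proof}

\begin{theorem}\label{classification}
Let $R$ be a complete local domain. Then $R^+$ is coherent if and only if either $\dim R\le1$, or $\dim R=2$ and the residue field is algebraic over a finite field.
\end{theorem}

\begin{proof}
The condition is sufficient by Theorem \ref{main2}. For the converse, the ring $R^+$ fails to be coherent in each of the remaining cases:
\begin{itemize}
\item if $R$ contains $\QQ$ and $\dim R\ge2$, by \cite{Pat};
\item if $R$ has characteristic $p$ and $\dim R\ge3$, by \cite{AH};
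\item if $R$ has mixed characteristic and $\dim R\ge3$, by \cite{Asg,Pat};
\item if $\dim R=2$ and the residue field has characteristic $p$ but is not algebraic over $\FF_p$, by Proposition \ref{propConverse}.\qedhere
\end{itemize}
\end{proof}

\end{document}
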